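\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage[top=35truemm,bottom=35truemm,left=30truemm,right=30truemm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\ep}{\varepsilon}
\newcommand{\hf}{\tfrac{1}{2}}
\newcommand{\pair}[1]{\langle #1 \rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title{On the highest Bessel derivatives for $p$-adic classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
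In this paper, we prove an analogue of Zelevinsky's theorem on highest derivatives
for $p$-adic orthogonal and unitary groups.
The first nonzero Bessel module of an arbitrary irreducible representation,
over a fixed supercuspidal representation, is irreducible,
and we compute it from the Langlands data of the Aubert dual.
As an application, we determine the first descent of every irreducible representation,
and all irreducible representations with a Bessel model for a given supercuspidal representation.
\end{abstract}

\tableofcontents

\section{Introduction}
The \textit{highest derivative} is a basic invariant of an irreducible representation
of a $p$-adic general linear group.
By Zelevinsky \cite[Theorem 8.1]{Z}, it is again irreducible,
and its multisegment is obtained by shortening every segment by one.
For an orthogonal or unitary group $G(V)$,
the Bernstein--Zelevinsky derivatives of $\pi$ are replaced by its Bessel modules $B_W(\pi)$.
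These are representations of $G(W)$, where $W$ runs over a Witt tower with $\dim V-\dim W$ odd.
For $\dim W=\dim V-1$, the module $B_W(\pi)$ is the restriction of $\pi$.
In general, its irreducible quotients are the subject of the Gan--Gross--Prasad problem \cite{GGP}.

\begin{defi}
Let $\sigma_c$ be an irreducible supercuspidal representation of $G(W_c)$.
\begin{enumerate}
\item
Let $W$ be the sum of $W_c$ and $m$ hyperbolic planes.
We write $B_m(\pi)$ for the direct summand of $B_W(\pi)$
whose irreducible subquotients have partial cuspidal support $\sigma_c$.
\item
The least $m$ with $B_m(\pi)\neq0$ is denoted by $h(\pi)$.
We call $D(\pi)=B_{h(\pi)}(\pi)$ the \textbf{highest Bessel derivative} of $\pi$ (over $\sigma_c$).
\end{enumerate}
\end{defi}

Bessel modules have been understood for several special classes of representations. For instance:
\begin{itemize}
\item
the descent method of Ginzburg--Rallis--Soudry \cite{GRS} produces generic representations
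from the deepest Bessel modules of certain Langlands quotients;
\item
Jiang--Zhang \cite{JZ} determined the first descent, i.e., the first nonzero $B_W(\pi)$,
for representations of orthogonal groups with generic $L$-parameters;
\item
Chen--Chong--Wang \cite{CCW} found the distinguished pair in the $L$-packets
of a relevant pair of $A$-parameters, and proved that relevance is necessary in the co-tempered case.
\end{itemize}
For general linear groups, highest derivatives are a key ingredient
in Chan's solution \cite{C} of the branching problem for all irreducible representations.
For classical groups, to our knowledge,
neither the index $h(\pi)$ nor the irreducibility of $D(\pi)$ was known in general.
\vskip 10pt

We settle both questions for every irreducible $\pi$.
The representation $D(\pi)$ is irreducible (Theorem \ref{irr}),
and it is given by an explicit rule (Theorem \ref{main}).
On the Langlands data of the Aubert dual, the rule shortens every segment by one, as for $\GL_n$,
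except along one chain of tempered blocks and one ladder of segments for each self-dual supercuspidal $\rho$.
The rule describes the first descent of any irreducible representation (Corollary \ref{descent}).
It also decides when $\sigma_c$ itself is a Bessel quotient (Corollary \ref{cusp}).
We do not determine the quotients of $B_m(\pi)$ for $m>h(\pi)$.
\vskip 10pt

The proof rests on the fact that $D$ commutes with Jacquet functors, up to a shift by $1/2$.
This connects $D$ with the derivatives along a supercuspidal representation,
studied by Jantzen \cite{J2} and Atobe \cite{At}.
For the irreducibility, we realize $D$ on a graded Hecke algebra by a sign idempotent.
This idea is due to Chan--Savin \cite{CS} in type $A$,
and our use of it is close to the centralizer construction of \cite{MO}.
For the explicit rule, we compute the order of vanishing of $D$ on intertwining operators,
in the manner of Shahidi's local coefficients.
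Similar chains and ladders occur in the description of theta lifts
by Atobe--Gan \cite{AG1} and Baki\'c--Hanzer \cite{BH}, but we make no use of the theta correspondence.
\vskip 10pt

The sections are arranged in the following way.
The facts we quote on classical groups and Hecke algebras are collected in \S\ref{s.rep}.
In \S\ref{s.bes}, we relate Bessel modules to parabolic induction and Jacquet functors.
The main theorems are stated and illustrated in \S\ref{s.main}, and they are proven in \S\ref{s.proof}.

\subsection*{Notation}
The field $F$ is non-archimedean local of characteristic zero, and $E$ is $F$ or a quadratic extension of $F$.
A space $V$ is a non-degenerate quadratic or Hermitian space over $E$ accordingly,
and $G(V)$ is its full isometry group.
Removing $k$ hyperbolic planes from $V$ gives $V_k$.
We write $|\cdot|$ for $|\det|_E$,
and $\tau^*$ for the conjugate contragredient of a representation $\tau$ of $\GL_k(E)$.
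The letter $\rho$ stands for an irreducible unitary supercuspidal representation of some $\GL_d(E)$,
and $\rho$ is called self-dual if $\rho\cong\rho^*$.
Exponents $x,y$ are real.
For a statement $P$, the symbol $\delta(P)$ is $1$ if $P$ holds, and $0$ otherwise.

\section{Representations of classical groups}\label{s.rep}

\subsection{Representations of $\GL_n(E)$}
A segment $[x,y]_\rho$, with $x-y\in\Z_{\geq0}$, has top $x$, bottom $y$ and center $(x+y)/2$.
Let $\Delta_\rho[x,y]$ be the unique irreducible subrepresentation, and $Z_\rho[x,y]$ the unique irreducible quotient, of
$\rho|\cdot|^x\times\rho|\cdot|^{x-1}\times\dots\times\rho|\cdot|^y$.
We omit them when $x=y-1$.
Linked segments have centers differing by at least $1$.

If $\tau^{(j)}$ is the last nonzero Bernstein--Zelevinsky derivative of $\tau$,
we put $\tau^-=\tau^{(j)}|\cdot|^{1/2}$. By \cite{Z},
\[
(\tau_1\times\tau_2)^-\cong\tau_1^-\times\tau_2^-,\qquad Z_\rho[x,y]^-=Z_\rho[x-\hf,y+\hf].
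\]

\subsection{Representations of $G(V)$}
Let $\Jac_k$ be the normalized Jacquet functor for the stabilizer of a $k$-dimensional isotropic subspace.
We call $\pi$ supercuspidal if $\Jac_k\pi=0$ for all $k\geq1$.
Every irreducible $\pi$ is a subquotient of some $\tau\rtimes\pi_c$
for a unique irreducible supercuspidal $\pi_c$, its \textbf{partial cuspidal support}.
For irreducible $\tau,\pi_1,\pi$, the MVW involution gives
\begin{equation}\label{mvw}
\tau\rtimes\pi_1\twoheadrightarrow\pi\iff\pi\hookrightarrow\tau^*\rtimes\pi_1.
\end{equation}

It is convenient to label $\pi$ by the Langlands data of its Aubert dual $\hat\pi$.
Suppose that $\hat\pi$ is the Langlands subrepresentation of
$\Delta_{\rho_1}[x_1,y_1]\times\dots\times\Delta_{\rho_r}[x_r,y_r]\rtimes\pi(\phi,\ep)$,
where $x_1+y_1\leq\dots\leq x_r+y_r<0$ and $\pi(\phi,\ep)$ is tempered.
With $\mm=\sum_i[x_i,y_i]_{\rho_i}$, we write
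\[
\pi=Z(\mm;\phi,\ep),
\]
and call $(\mm;\phi,\ep)$ the \textbf{data} of $\pi$.
When $\mm=0$, we write $Z(\phi,\ep)$ and say that $\pi$ is co-tempered.
Then $\pi$ is the unique irreducible quotient of
$Z_{\rho_1}[x_1,y_1]\times\dots\times Z_{\rho_r}[x_r,y_r]\rtimes Z(\phi,\ep)$.
Since unlinked segments commute, we obtain:
\begin{equation}\label{add}
\parbox{0.85\textwidth}{If $x+y<0$ and $[x,y]_\rho$ is not linked with any segment of $\mm$ of smaller center,
then $Z(\mm+[x,y]_\rho;\phi,\ep)$ is the unique irreducible quotient of $Z_\rho[x,y]\rtimes Z(\mm;\phi,\ep)$.}
\end{equation}

Fix $\rho$ and $x\neq0$.
We say that $\pi_1$ is the \textbf{highest $x$-derivative} of $\pi$, of order $k$,
if $\hat\pi_1=D^{(k)}_{\rho|\cdot|^x}(\hat\pi)$ is the highest derivative in the sense of \cite{At}.
In this case, $\pi_1$ is irreducible.
For each $j$, the representation $(\rho|\cdot|^x)^j\rtimes\pi_1$ has a unique irreducible quotient, which occurs in it once.
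For $j=k$, this quotient is $\pi$ (\cite[Proposition 2.7]{At}).

\subsection{Co-tempered representations}
Fix $\pi_c$.
For self-dual $\rho$, let $\alpha=\alpha_\rho\in\hf\Z_{\geq0}$ be the reducibility point of $\rho|\cdot|^x\rtimes\pi_c$.
A summand $\rho\boxtimes S_{2A+1}$ of $\phi$ is called a \textbf{block} $A$ (for $\rho$),
and $m(A)$ denotes its multiplicity.
It is \textbf{good} if $\rho$ is self-dual and $A\in\alpha+\Z$.
The character $\ep$ attaches a sign $\ep(A)$ to each good block.
When $\alpha\notin\Z$, we add a \textbf{virtual block} $-1/2$ with $m(-1/2)=1$ and $\ep(-1/2)=+$.
Put $Z_A=Z_\rho[A,-A]$.

We need the following properties of the classification of tempered representations.
They are due to M{\oe}glin--Tadi\'c \cite{MT} and Jantzen \cite{J0,J1,J2}.
For their translation into $L$-parameters, see \cite{Moe}, \cite{At2} and \cite[Proposition 3.6]{At}.
Any labeling with these properties can be used in this paper.

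\begin{thm}\label{temp}
\begin{enumerate}
\item
The representation $Z(\phi,\ep)$ is supercuspidal if and only if all blocks are good and of multiplicity one,
and every block $A>0$ is preceded by a block $A-1$ of the opposite sign.
The blocks of $\pi_c=Z(\phi_c,\ep_c)$ for $\rho$ are the good $A\leq\alpha-1$.

\item
The representation $Z_A\rtimes Z(\phi,\ep)$ is the direct sum of the representations
$Z(\phi\oplus(\rho\oplus\rho^*)\boxtimes S_{2A+1},\tilde\ep)$, where $\tilde\ep$ runs over the extensions of $\ep$.
So it has length two if $A$ is good and $m(A)=0$, and it is irreducible otherwise.

\item
Let $x>0$ be good, and put $\mu=m(x)$.
To \textbf{lower} a copy of $x$ means to replace it by $x-1$, and to discard it if $x=1/2$.
The new copy takes the sign of $x-1$ if $m(x-1)>0$, and the sign of $x$ otherwise.
\begin{itemize}
\item
If $\mu=0$, or $m(x-1)=0$, or $\ep(x)=\ep(x-1)$,
then the highest $x$-derivative of $Z(\phi,\ep)$ has order $\mu$, and it is obtained by lowering all copies of $x$.
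\item
Otherwise it has order $\mu-1$.
For odd $\mu$, one lowers $\mu-1$ copies.
For even $\mu$, one lowers $\mu-2$ copies, and replaces the other two by the segment $[x-1,-x]_\rho$.
\end{itemize}

\item
Let $\pi,\pi_1$ be irreducible, with $\rho'|\cdot|^x\rtimes\pi_1\twoheadrightarrow\pi$.
Then their data agree for every $\rho\not\cong\rho',\rho'^*$.
\end{enumerate}
\end{thm}

\subsection{Graded Hecke algebras}
Let $\WW_n$ be the Weyl group of type $B_n$,
with simple reflections $s_1,\dots,s_{n-1}$ and $t$, where $t$ changes the sign of the last letter.
The algebra $\HH_n(a)$ is generated by $\C[\WW_n]$ and $\C[x_1,\dots,x_n]$, subject to
\[
x_is_i-s_ix_{i+1}=1,\qquad x_nt+tx_n=-2a,
\]
and to the condition that each simple reflection commutes with the variables it fixes.
The map $t\mapsto-t$ identifies $\HH_n(a)$ with $\HH_n(-a)$.
Leaving out $t$ gives the algebra of type $A$, and in that case $\WW_n$ means the symmetric group.

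\begin{thm}[Heiermann \cite{H1,H2}, Lusztig \cite{L}; see also \cite{S}]\label{hecke}
Fix $\pi_c$, and choose one $\rho$ from each set $\{\rho,\rho^*\}$.
Consider the representations of finite length whose cuspidal supports consist of $\pi_c$ and $n_\rho$ real twists of each $\rho$.
There is an equivalence $\pi\mapsto M(\pi)$ from this category
to the finite-dimensional modules with real weights over $\bigotimes_\rho\HH_\rho$.
Here $\HH_\rho=\HH_{n_\rho}(\pm\alpha_\rho)$ if $\rho$ is self-dual, and $\HH_\rho$ is of type $A$ otherwise.
The equivalence is compatible with parabolic induction and Jacquet functors.
A weight $(x_1,\dots,x_n)$ corresponds to the constituent
$\rho^*|\cdot|^{-x_1}\boxtimes\dots\boxtimes\rho^*|\cdot|^{-x_n}\boxtimes\pi_c$ of the minimal Jacquet module.
\end{thm}

Thus $Z_\rho[x,x-1]$ corresponds to a character with $s_i=1$.
The two characters of $\HH_1(a)$ are $(t,x_1)=(-1,a)$ and $(t,x_1)=(1,-a)$.
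The Aubert dual corresponds to the involution which negates the variables and the simple reflections.

\begin{lem}\label{weights}
Let $M$ and $M_0$ be modules over $\bigotimes_\rho\HH_\rho$ with the same weights, counted with multiplicity.
If $M_0$ is simple, then $M$ is obtained from $M_0$ by replacing $t$ with $-t$ in some factors whose parameter is $0$.
In particular, $M$ is simple.
\end{lem}
\begin{proof}
For nonzero parameters, the formal characters of simple modules are linearly independent
(\cite[Theorem 5.5]{EM}; see also \cite{BC}).
The algebra $\HH_n(0)$ is the crossed product of the algebra of type $D_n$ with $\Z/2\Z$,
and the general case follows by Clifford theory.
\end{proof}

\subsection{Intertwining operators}
Put $\OO=\C[[s]]$.
We regard $\tau|\cdot|^s\rtimes\pi_1$ as a representation over $\OO$, and the standard intertwining operator
\[
I(\tau,\pi_1)\colon\tau|\cdot|^s\rtimes\pi_1\longrightarrow\tau^*|\cdot|^{-s}\rtimes\pi_1
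\]
as a map defined over $\C((s))$.
On Jacquet modules, it carries the open cell of the source identically to the closed cell of the target.
This property characterizes it.

\begin{lem}\label{pole}
Let $\pi_1=Z(\mm;\phi,\ep)$ and $Z=Z_\rho[x,y]$. Assume one of the following.
\begin{enumerate}
\item[(a)]
We have $x+y<0$, and no segment $[x',y']_\rho$ of $\mm$ with $y'-y\in\Z$ has smaller center.
In this case, let $p$ be the multiplicity of $[x,y]_\rho$ in $\mm$.
\item[(b)]
We have $x=y>0$, and the highest $x$-derivative of $\pi_1$ has order zero. In this case, let $p=0$.
\end{enumerate}
Then $I(Z,\pi_1)$ has a pole of order exactly $p$,
and the image of its leading coefficient is the unique irreducible quotient of $Z\rtimes\pi_1$.
\end{lem}
\begin{proof}
In both cases, this quotient occurs once, and it is the unique irreducible subrepresentation of $Z^*\rtimes\pi_1$.
So it is the image of any nonzero map.
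In case (b), no other cell has the exponent of the open cell, so that the operator is holomorphic and nonzero.

In case (a), we apply the Aubert involution on Hecke modules, which preserves the cells.
The operator is then induced by an operator on a standard module, and it factors into rank one operators.
By \cite{W1}, these are holomorphic,
except that each segment equal to $[x,y]_\rho$ contributes a simple pole with scalar residue.
The leading coefficient is nonzero on the Langlands quotient,
since its composite with the long intertwining operator for $\mm$ is the one for $\mm+[x,y]_\rho$.
\end{proof}

\section{Bessel modules}\label{s.bes}

\subsection{Mackey theory}
We fix an anisotropic line $L$, and two Witt towers $\{V\}$ and $\{W\}$ such that $V$ is Witt equivalent to $W\perp L$.
For each $V$ and $W$, the larger group contains a Bessel subgroup,
the semidirect product of the smaller group with a unipotent group $N$ carrying a character $\psi$ (\cite[\S12]{GGP}).
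For a smooth representation $\pi$ of $G(V)$, put
\[
B_W(\pi)=\pi_{N,\psi}\ \text{ if }\dim W<\dim V,\qquad
B_W(\pi)=\text{c-}\mathrm{Ind}_{G(V)N}^{G(W)}(\pi\otimes\psi^{-1})\ \text{ otherwise}.
\]
This is an exact functor. We define $B_V(\sigma)$ symmetrically, so that
\[
\pair{\pi,\sigma}\coloneqq(B_W(\pi)\otimes\sigma)_{G(W)}\cong(\pi\otimes B_V(\sigma))_{G(V)}.
\]
This space has dimension at most one when $\pi$ and $\sigma$ are irreducible (\cite{AGRS}, \cite[\S15]{GGP}).

\begin{prop}\label{mackey}
Let $\tau$ be a smooth representation of $\GL_k(E)$.
Then $B_W(\tau\rtimes\pi)$ has a filtration, natural in $\tau$ and $\pi$, with successive quotients
\[
\tau^{(j)}|\cdot|^{1/2}\rtimes B_{W_{k-j}}(\pi),\qquad 0\leq j\leq k.
\]
The term $j=0$ is a quotient, and a term is zero if $W_{k-j}$ does not exist.
The same holds with the towers exchanged.
\end{prop}
\begin{proof}
This is standard (see \cite[\S15]{GGP}, \cite[Chapter 5]{GRS}, \cite{MW}), and we recall the argument.
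Suppose first that $\tau\rtimes\pi$ is a representation of $G(W\perp L)$.
By Witt's theorem, $G(W)$ has at most two orbits on the isotropic $k$-spaces $X\subset W\perp L$,
according as $X\subset W$ or not.
The closed orbit gives the term $j=0$.
The stabilizer of a point of the open orbit maps onto the product of $G(V)$ and the mirabolic subgroup of $\GL(X)$.
The Bernstein--Zelevinsky filtration of $\tau$ then gives the terms $j\geq1$.

For other $W$, we work in fixed Bernstein components and use auxiliary characters $\chi$ of $E^\times$.
They are chosen so that the inertial classes of all the $\chi$ and $\chi^*$ are distinct, and occur nowhere else.
A term of the filtration still containing an auxiliary character can be discarded.
Hence the first case gives $\pair{\chi\rtimes\pi,\sigma}\cong\pair{\pi,\sigma}$ when $\dim V<\dim W$:
complete $\pi$ and $\chi\rtimes\pi$ to representations of $G(W\perp L)$ by further characters.
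The symmetric statement holds too.
When $\dim V>\dim W$, choose a product $\tau'$ of auxiliary characters
such that $\tau'\rtimes\sigma$ lives in dimension $\dim V+1$. Then
\[
\pair{\pi,\sigma}\cong\pair{\pi,\tau'\rtimes\sigma}\cong\pair{\chi\rtimes\pi,\tau'\rtimes\sigma}
\cong\pair{\chi\rtimes\pi,\sigma}.
\]
These isomorphisms are natural, and they also hold for the derived functors.
Now add auxiliary characters to $\tau$, or to a test representation $\sigma$ of $G(W)$, so as to reach the first case.
Then remove them from each term, by these isomorphisms and the geometric lemma.
Taking $\sigma$ projective, we obtain the filtration.
\end{proof}

From now on we fix $\sigma_c$, and use the notation $B_m$, $h$, $D$ of the introduction,
also for reducible representations and for representations over $\OO$.
We say that $m$ is the \textbf{level} of $B_m$.

\begin{prop}\label{jac}
There is a natural surjection
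\[
\Jac_kB_m(\pi)\twoheadrightarrow|\cdot|^{1/2}\otimes B_{m-k}(\Jac_k\pi),
\]
where the twist is on the factor $\GL_k(E)$.
Consequently $h(\Jac_k\pi)\geq h(\pi)-k$.
The surjection is an isomorphism when $m\leq h(\pi)$.
\end{prop}
\begin{proof}
Compute $\pair{\pi,\tau\rtimes\sigma}$ in two ways:
by Frobenius reciprocity, and by Proposition \ref{mackey} for $B_V(\tau\rtimes\sigma)$.
As $\tau$ and $\sigma$ are arbitrary, the term $j=0$ gives the surjection, and the inequality follows.
A term with $j>0$ is built from $B_{m-k}(\Jac_{k-j}\pi)$.
If $m\leq h(\pi)$, this vanishes by the inequality.
\end{proof}

\begin{cor}\label{leib}
\begin{enumerate}
\item
If $\pi$ is irreducible with partial cuspidal support $\pi_c$, and if $B_0(\pi_c)=0$, then $B_m(\pi)=0$ for all $m$.
\item
Let $\tau^-$ be a representation of $\GL_l(E)$.
Then $h(\tau\rtimes\pi)=h(\pi)+l$ and $D(\tau\rtimes\pi)\cong\tau^-\rtimes D(\pi)$, naturally in $\tau$ and $\pi$.
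\end{enumerate}
\end{cor}
\begin{proof}
If $h(\pi_c)=m>0$, then $\Jac_mD(\pi_c)=0$ by Proposition \ref{jac}, which is absurd.
The rest follows from Proposition \ref{mackey}.
\end{proof}

\subsection{The lowest level}
We now assume that $B_0(\pi_c)\neq0$, so that $B_0(\pi_c)=\sigma_c$.
The pairs $(\pi_c,\sigma_c)$ with this property are described by root numbers,
by the tempered Gan--Gross--Prasad conjecture (\cite{W2,BP,AG2}).
All representations of the groups $G(V)$ below have partial cuspidal support $\pi_c$.

\begin{lem}\label{sgn}
For each self-dual $\rho$, the sign of $t$, and hence the parameter $a=\pm\alpha_\rho$, can be chosen as follows.
For every $\pi$ of finite length, the multiplicity of $\sigma_c$ in $B_0(\pi)$
is the multiplicity of the sign character of $\prod_\rho\WW_{n_\rho}$ in $M(\pi)$.
\end{lem}
\begin{proof}
Let $P$ be Bernstein's projective generator, induced from the universal unramified twist of a supercuspidal representation.
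Its endomorphism algebra is an affine Hecke algebra \cite{H1,H2}, with Bernstein subalgebra $R$.
By Corollary \ref{leib}, $B_0(P)=\sigma_c\otimes U$ with $U$ free of rank one over $R$,
and $B_0$ is given by the tensor product with $U$.
By \cite{CS} and \cite[\S3.1]{BS}, a module which is free of rank one over $R$
is induced from a character of a maximal finite Hecke subalgebra, in each factor.
So it is a polynomial module, on which the generators act by Demazure--Lusztig operators.
Lusztig's isomorphisms change only the coefficients of these operators, by units.
Thus $U$ corresponds to the module induced from a character $\omega$ of $\prod_\rho\WW_{n_\rho}$,
and $B_0$ counts the multiplicity of $\omega$.

By Corollary \ref{leib}, $B_0$ kills representations induced from $Z_\rho[x,x-1]$. Hence $\omega(s_i)=-1$.
Choose the sign of $t$ so that $\omega(t)=-1$ in rank one.
Then $B_0$ kills representations induced from the character $t=1$, so that $\omega(t)=-1$ in every rank.
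\end{proof}

\section{The highest Bessel derivative}\label{s.main}

\subsection{Statements}
We keep the pair $(\pi_c,\sigma_c)$, and mark the invariants of $\sigma_c=Z(\phi'_c,\ep'_c)$ with a prime.

\begin{thm}\label{irr}
For every irreducible $\pi$ with partial cuspidal support $\pi_c$, the representation $D(\pi)$ is irreducible.
Moreover, $\alpha'_\rho=|a+1/2|$ for each self-dual $\rho$, so that $\alpha'_\rho=\alpha_\rho\pm1/2$.
\end{thm}

To describe $D(\pi)$, we attach a sign $\kappa=\kappa_\rho$ to each self-dual $\rho$.
It depends only on $(\pi_c,\sigma_c)$.
\begin{itemize}
\item
If $0<\alpha\in\Z$ and $\alpha'=\alpha\pm1/2$, put $\kappa=\mp\ep_c(0)$.
\item
If $0<\alpha'\in\Z$ and $\alpha'=\alpha\pm1/2$, put $\kappa=\pm\ep'_c(0)$.
\item
If $\alpha=0$, exactly one summand of $\rho\rtimes\pi_c$ has $B_0\neq0$. Let $\kappa$ be the sign of its block $0$.
\item
If $\alpha'=0$, exactly one summand of $\rho\rtimes\sigma_c$ is a quotient of $B_d(\pi_c)$.
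Let $\kappa$ be the sign of its block $0$.
\end{itemize}

\begin{defi}\label{chain}
Let $\pi=Z(\mm;\phi,\ep)$, and let $\rho$ be self-dual.
\begin{enumerate}
\item
The \textbf{chain} $\CC(\pi)$ for $\rho$ is empty except in two cases.
\begin{itemize}
\item
If $\alpha\in\Z$, $m(0)>0$ and $\kappa\ep(0)=-$, it starts at $A_0=0$.
\item
If $\alpha\notin\Z$, and the number of good blocks $A\geq0$ for $\rho$, counted with multiplicity,
is not congruent to $\alpha'$ modulo $2$, it starts at $A_0=-1/2$.
\end{itemize}
In these cases, $\CC(\pi)=\{A_0,A_0+1,\dots,c\}$, where $c$ is maximal subject to the following conditions:
all these blocks occur, their signs alternate, and $m(A)$ is odd for $A_0\leq A<c$.
We say that the chain has an \textbf{even end} if $m(c)$ is even.

\item
Suppose that $\CC(\pi)\neq\emptyset$. Put $t_0=c$ for an even end, and $t_0=c+1$ otherwise.
For $i=1,2,\dots$, let $t_i$ be the largest $x<t_{i-1}$ such that $[x,-c-i]_\rho$ occurs in $\mm$, as long as there is one.
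The segments $[t_i,-c-i]_\rho$, one copy of each, form the \textbf{ladder} for $\rho$.
The ladder is empty if the chain is empty.
\end{enumerate}
\end{defi}

The following is our main result.

\begin{thm}\label{main}
Let $\pi=Z(\mm;\phi,\ep)$ have partial cuspidal support $\pi_c$.
Then the data of $D(\pi)$ are obtained as follows, for each $\rho$.
Empty segments and resulting blocks $-1/2$ are discarded.
\begin{enumerate}
\item
A segment $[x,y]$ of the ladder becomes $[x-\hf,y-\hf]$.
Every other segment $[x,y]$ of $\mm$ becomes $[x-\hf,y+\hf]$.
\item
A block $A\geq0$ outside the chain becomes $A-1/2$, with the sign $\kappa\ep(A)$ if it is good.
\item
If $A\in\CC(\pi)$ and $m(A)$ is odd, one copy becomes $A+1/2$ with the sign $\kappa\ep(A)$.
The other copies become $A-1/2$ with the sign $-\kappa\ep(A)$.
\item
At an even end $c$, two copies become the segment $[c-\hf,-c-\hf]$.
The other copies become $c-1/2$ with the sign $-\kappa\ep(c)$.
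\end{enumerate}
\end{thm}

In particular, $h(\pi)$ can be read off from the size of these data.
Since $B_W(\pi)$ is the direct sum of its parts over the various $\sigma_c$, we obtain two consequences.

\begin{cor}\label{descent}
Let $\pi$ be irreducible, and let $W$ be the smallest space in its tower with $B_W(\pi)\neq0$.
Then $B_W(\pi)$ is semisimple and multiplicity-free.
It is the direct sum of the representations given by Theorem \ref{main},
for those $\sigma_c$ with $B_0(\pi_c)\neq0$ for which the resulting data are of minimal size.
\end{cor}

\begin{cor}\label{cusp}
An irreducible $\pi=Z(\mm;\phi,\ep)$ has $\sigma_c$ as a quotient of $B_{W_c}(\pi)$ if and only if
\begin{itemize}
\item $\pi_c$ has this property;
\item every segment of $\mm$ has length one, all ladders are empty, and no chain has an even end;
\item the rules (2) and (3) turn $\phi$ into $\phi'_c$.
\end{itemize}
\end{cor}

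For example, every irreducible representation of an anisotropic $\mathrm{O}_2$ is supercuspidal.
So Corollary \ref{cusp} lists all irreducible representations of $\mathrm{O}_{2n+1}$ with a given anisotropic Bessel model.

\subsection{Examples}
First, let $\pi$ be the Steinberg representation of the split $\mathrm{O}_{2n+1}$,
with $\pi_c$ the trivial representation of $\mathrm{O}_1$.
Here $\rho=\mathbf{1}$, $\alpha=1/2$, $\phi=0$, and $\mm$ consists of the points $-1/2,\dots,-n+1/2$.
If $W_c=0$, then $\alpha'=0$ and there is no chain. All segments disappear, and we recover the Whittaker model.
If $\sigma_c$ is the trivial representation of an anisotropic $\mathrm{O}_2$, then $\alpha'=1$.
The chain is $\{-1/2\}$, and all of $\mm$ is the ladder.
Hence $h(\pi)=n$, and $D(\pi)$ is a Steinberg representation of the quasi-split $\mathrm{O}_{2n+2}$.

Next, let $\alpha=1$, and suppose that the data of $\pi$ for $\rho$ are
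\[
\mm=[2,-3]+[1,-3]+[0,-3]+[-1,-4],\qquad(\phi,\ep)=(0^-,1^+,2^-,2^-,4^+).
\]
If $\alpha'=1/2$, then $\kappa=-$, and everything is shortened.
If $\alpha'=3/2$, then $\kappa=+$.
The chain is $\{0,1,2\}$ with an even end, and the ladder is $[1,-3],[-1,-4]$.
In this case, the data of $D(\pi)$ for $\rho$ are
\[
2\cdot[\tfrac32,-\tfrac52]+[-\tfrac12,-\tfrac52]+[\tfrac12,-\tfrac72]+[-\tfrac32,-\tfrac92],
\qquad\left((\tfrac12)^-,(\tfrac32)^+,(\tfrac72)^+\right).
\]

\section{Proofs of Theorems \ref{irr} and \ref{main}}\label{s.proof}

\subsection{Irreducibility}
Let $e_k$ be the sign idempotent of the group $\WW_k\subset\WW_n$ acting on the last $k$ letters.

\begin{prop}\label{alg}
Let $M$ be a simple $\HH_n(a)$-module.
Let $k$ be maximal with $e_kM\neq0$, and put $m=n-k$.
Write $t_m$ for the sign change of the $m$-th letter.
Then the operators
\[
x_1-\hf,\dots,x_m-\hf,\qquad s_1,\dots,s_{m-1},\qquad-t_m
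\]
make $e_kM$ a simple $\HH_m(-a-1/2)$-module.
This module and the central character of $M$ determine $M$.
The same holds in type $A$, without $t_m$.
\end{prop}
\begin{proof}
We treat type $B$; type $A$ is the same but simpler. Put $e=e_k$ and $\HH=\HH_n(a)$.
Label the irreducible representations of $\WW_n$ by bipartitions $(\lambda;\mu)$, the sign character being $(\emptyset;1^n)$.
Since $e_{k+1}M=0$, Pieri's rule shows that $\mu$ has at most $k$ rows whenever $(\lambda;\mu)$ occurs in $M$.
For such a type, $e$ gives zero unless $\mu$ has exactly $k$ rows,
and it then gives the irreducible representation of $\WW_m$ obtained by deleting the first column of $\mu$.
Different types give different representations.
Therefore each element of $e\C[\WW_n]e$ acts on $eM$ as an element of $\C[\WW_m]$, which can be chosen independently of $M$.

The listed operators commute with $e$, and only one relation needs to be checked.
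Let $s_{mj}$ denote a transposition, and put $J=\sum_{j>m}(s_{mj}+t_ms_{mj}t_m)$.
The identity $x_i=s_ix_{i+1}s_i+s_i$ gives
\[
x_mt_m+t_mx_m=-2a+t_mJ.
\]
Here $J$ is the Jucys--Murphy element of the group $\WW_{k+1}$ on the last $k+1$ letters.
The types of this group which meet $eM$ are $(1;1^k)$ and $(\emptyset;2,1^{k-1})$.
On their $e$-parts, $(t_m,J)$ acts by $(1,0)$ and $(-1,2)$, respectively.
So $J=1-t_m$ on $eM$, and
\[
(x_m-\hf)(-t_m)+(-t_m)(x_m-\hf)=2a+1,
\]
as required.

The $e\HH e$-module $eM$ is simple and determines $M$.
Let $\mathcal{Z}=\C[x_1,\dots,x_n]^{\WW_n}$ be the center, and put $R_m=\C[x_1,\dots,x_m]$.
It remains to show that $e\HH e$ is spanned by $\mathcal{Z}\cdot R_m\cdot e\C[\WW_n]e\cdot R_m$.
By induction on the degree, we may work in $\C[x_1,\dots,x_n]\rtimes\WW_n$.
Consider $efwe$, with $f$ a monomial and $w\in\WW_n$.
Let $S$ be the set of $i>m$ such that $w^{-1}$ sends $i$ to $\pm j$ with $j>m$.
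A variable $x_i$ with $i\notin S$ can be pulled out, on the left or on the right, as an element of $R_m$.
So we may assume that $f$ involves only the $x_i$ with $i\in S$.
The group $\WW_S$ of signed permutations of $S$ and its conjugate $w^{-1}\WW_Sw$ both lie in $\WW_k$.
Hence we may average $f$ over $\WW_S$, and it becomes a polynomial in the sums $\sum_{i\in S}x_i^{2r}$.
Each such sum is an element of $\mathcal{Z}$ minus $\sum_{i\notin S}x_i^{2r}$, and we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{irr}]
Write $M(\pi)=\bigotimes_\rho M_\rho$, and let $k_\rho$ and $m_\rho$ be as in Proposition \ref{alg}.
By Proposition \ref{jac}, $h(\pi)$ is the least $m$ with $B_0(\Jac_m\pi)\neq0$, and for this $m$,
\[
\Jac_mD(\pi)\cong|\cdot|^{1/2}\otimes B_0(\Jac_m\pi).
\]
By Lemma \ref{sgn}, it follows that
\begin{equation}\label{h}
h(\pi)=\sum_\rho d_\rho m_\rho,
\end{equation}
where $\rho$ is a representation of $\GL_{d_\rho}(E)$.
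It also follows that $D(\pi)$ has finite length, with the same weights as the module $\bigotimes_\rho e_{k_\rho}M_\rho$ of Proposition \ref{alg}.

Apply this to the character $(t,x_1)=(1,-a)$ of $\HH_1(a)$.
We obtain a one-dimensional module over $\HH_1(\alpha')$ of weight $-a-1/2$, so that $\alpha'=|a+1/2|$.
Now Proposition \ref{alg} and Lemma \ref{weights} show that $D(\pi)$ is irreducible.
\end{proof}

\subsection{Adding a segment}
\begin{lem}\label{two}
Let $\pi_1$ be irreducible, and let $\pi$ be an irreducible quotient of $Z_\rho[x,y]\rtimes\pi_1$.
Put $l=x-y+1$. Then exactly one of the following holds:
\begin{enumerate}
\item
$h(\pi)=h(\pi_1)+d(l-1)$, and $D(\pi)$ is a quotient of $Z_\rho[x-\hf,y+\hf]\rtimes D(\pi_1)$;
\item
$h(\pi)=h(\pi_1)+dl$, and $D(\pi)$ is a quotient of $Z_\rho[x-\hf,y-\hf]\rtimes D(\pi_1)$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $Z=Z_\rho[x,y]$.
Corollary \ref{leib} gives $h(\pi)\geq h(\pi_1)+d(l-1)$, and it gives (1) in the case of equality.
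By \eqref{mvw}, $\Jac_{dl}\pi$ surjects onto $Z^*\boxtimes\pi_1$.
So Proposition \ref{jac} gives $h(\pi)\leq h(\pi_1)+dl$.
In the case of equality, it also gives a surjection from $\Jac_{dl}D(\pi)$ onto $Z^*|\cdot|^{1/2}\boxtimes D(\pi_1)$,
and (2) follows by \eqref{mvw}.
Finally, $h(\pi)-h(\pi_1)$ is divisible by $d$, by \eqref{h}.
\end{proof}

In case (1), we say that $\pi$ is \textbf{tight} in $Z_\rho[x,y]\rtimes\pi_1$.

By Lemma \ref{two} for $l=1$ and Theorem \ref{temp} (4), removing a twist of $\rho'$ from $\pi$
affects neither the data of $\pi$ nor the data of $D(\pi)$ for $\rho\not\cong\rho',\rho'^*$.
Hence, to prove Theorem \ref{main}, we may assume that the cuspidal support of $\pi$
consists of $\pi_c$ and twists of a single $\rho$ or $\rho^*$.
We do so from now on, and we measure $h$ in units of $d$.

\subsection{Orders of intertwining operators}
Let $\Pi$ have finite length, and let $x\neq0$.
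At the level $h(\Pi)$, the operator $I(\rho|\cdot|^x,\Pi)$ induces a map between two lattices,
both isomorphic to $\OO\otimes D(\Pi)$ by Corollary \ref{leib}.
We say that $\Pi$ has \textbf{order} $n_x(\Pi)=n$ if $s^{-n}$ times this map is an isomorphism of lattices.
An irreducible $\Pi$ has an order, by Theorem \ref{irr}.
If $\Pi$ has an order, then every irreducible subquotient $\Pi'$ with $h(\Pi')=h(\Pi)$ has the same order.

The \textbf{symmetrized data} of an irreducible $\pi$ consist of the segments $[x,y]_\rho$ of $\mm$,
the segments $[-y,-x]_\rho$ for $[x,y]_{\rho^*}$ in $\mm$, and the segments $[A,-A]_\rho$ for the blocks $A\geq0$.
Let $\mu_z(\pi)$ be the number of them containing $z$. It depends only on the cuspidal support. Put
\[
u_z(\pi)=\mu_z(\pi)-\mu_{z+1/2}(D(\pi)).
\]

\begin{prop}\label{order}
For irreducible $\pi$ and $x\neq0$, we have
\[
n_x(\pi)=u_{x-1}(\pi)-u_x(\pi)+\delta(x=\hf\in\alpha+\Z),
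\]
where the last term is omitted if $\rho$ is not self-dual.
\end{prop}
\begin{proof}
First let $\pi=\pi_c$.
The operator is holomorphic, and it is invertible unless $\rho$ is self-dual and $x=\pm a$.
At these points, its composite with the reverse operator has a simple zero.
By Lemma \ref{sgn}, the constituent with $B_0\neq0$ lies in the kernel exactly when $x=-a$.
So $n_x(\pi_c)=\delta(x=-a)$.
By Theorem \ref{temp} (1), for $z\in\alpha+\Z$, we have
$u_z(\pi_c)=\delta(0\leq z\leq\alpha-1)$ if $\alpha'=\alpha-1/2$,
and $u_z(\pi_c)=-\delta(-\alpha\leq z<0)$ if $\alpha'=\alpha+1/2$.
The formula follows in this case.

Next let $\tau=Z_\rho[z,z']$, and consider the standard operator
$\rho|\cdot|^{x+s}\times\tau\to\tau\times\rho|\cdot|^{x+s}$.
It has a simple pole at $x=z$, and it is holomorphic elsewhere.
Its leading coefficient is invertible unless $x=z+1$ or $x=z'-1$.
At these two points, its composite with the reverse operator has a simple zero,
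and the last Bernstein--Zelevinsky derivative comes from the constituent not attached to a single segment.
This constituent is the kernel for $x=z+1$, and the image for $x=z'-1$.
So the induced map on the last derivatives has order $\delta(z=x-1)-\delta(z=x)$.
Now $I(\rho|\cdot|^x,\tau\rtimes\Pi)$ is the composite of this operator, of $\tau\rtimes I(\rho|\cdot|^x,\Pi)$,
and of the analogous operator $\tau\times\rho^*|\cdot|^{-x-s}\to\rho^*|\cdot|^{-x-s}\times\tau$.
By the naturality in Corollary \ref{leib}, we obtain the following rule:
\begin{equation}\label{mult}
\parbox{0.85\textwidth}{$n_x(\tau\rtimes\Pi)-n_x(\Pi)$ is the number of tops of $\tau$ and $\tau^*$ equal to $\rho|\cdot|^{x-1}$,
minus the number equal to $\rho|\cdot|^x$.}
\end{equation}

Finally let $\pi$ be general, and put $\sigma=D(\pi)$.
Let $x_j$ and $y_i$ be the exponents of $\rho$ in the cuspidal supports of $\pi$ and $\sigma$. Consider
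\[
\Xi=\prod_iZ_\rho[y_i+\hf,y_i-\hf]\times\prod_j\rho|\cdot|^{x_j}\rtimes\pi_c,
\qquad
\Xi'=\prod_i\left(\rho|\cdot|^{y_i+1/2}\times\rho|\cdot|^{y_i-1/2}\right)\rtimes\pi.
\]
They have the same cuspidal support,
and $D(\Xi)=\prod_i\rho|\cdot|^{y_i}\rtimes\sigma_c$ and $D(\Xi')=\sigma$.
Let $\Sigma$ be the set of irreducible representations with the same weights as $\sigma$.
By Proposition \ref{alg}, at most $\#\Sigma$ irreducible representations with this cuspidal support
have their highest Bessel derivative in $\Sigma$.
Every element of $\Sigma$ occurs in $D(\Xi)$, so all of these representations occur in $\Xi$.
In particular, the constituent of $\Xi'$ with derivative $\sigma$ occurs in $\Xi$, and hence $n_x(\Xi)=n_x(\Xi')$.

Apply \eqref{mult} to both sides. The tops $y_i+1/2$ cancel, as do those of the duals.
What remains is the contribution of the $x_j$, minus that of the exponents of $\sigma$ lowered by $1/2$.
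This is the asserted formula.
\end{proof}

\begin{prop}\label{crit}
Let $Z=Z_\rho[x,y]$, $\pi_1$ and $p$ be as in Lemma \ref{pole}, and let $\pi$ be the irreducible quotient of $Z\rtimes\pi_1$.
Let $p'$ be the order of the pole of $I(Z^-,D(\pi_1))$, with $p'=0$ if $x=y$.
Then $\pi$ is tight if and only if
\[
p+n_y(\pi_1)=p'.
\]
\end{prop}
\begin{proof}
Put $\sigma_1=D(\pi_1)$.
At the level $h(Z\rtimes\pi_1)$, the operator $I(Z,\pi_1)$ induces $f(s)I(Z^-,\sigma_1)$ for some $f\in\C((s))$,
since such operators are unique up to a scalar.
By Lemma \ref{pole} and exactness, $\pi$ is tight if and only if $s^pf(s)I(Z^-,\sigma_1)$ is nonzero at $s=0$.
So it suffices to show that $f$ has order $n_y(\pi_1)$. For $x=y$, this is the definition.

Let $x>y$, and put $Z'=Z_\rho[x,y+1]$, so that $Z^-=Z'|\cdot|^{-1/2}$.
In the Jacquet modules over $\C((s))$, consider the part on which the general linear group acts through $Z'^*|\cdot|^{-s}$.
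For $Z|\cdot|^s\rtimes\pi_1$, its intersection with the lattice is the open cell
$Z'^*|\cdot|^{-s}\boxtimes(\rho|\cdot|^{y+s}\rtimes\pi_1)$.
For $Z^*|\cdot|^{-s}\rtimes\pi_1$, the projection of the lattice to this part is the closed cell
$Z'^*|\cdot|^{-s}\boxtimes(\rho^*|\cdot|^{-y-s}\rtimes\pi_1)$.
Factor $I(Z,\pi_1)$ along the embedding $Z\hookrightarrow\rho|\cdot|^y\times Z'$.
We see that it induces $I(\rho|\cdot|^y,\pi_1)$ between these cells, up to a nonzero constant.

By Proposition \ref{jac} and exactness, $D$ carries these two lattices to
the open cell of $Z^-|\cdot|^s\rtimes\sigma_1$ and the closed cell of $(Z^-)^*|\cdot|^{-s}\rtimes\sigma_1$.
Between those, $I(Z^-,\sigma_1)$ induces the identity. Hence $f$ has order $n_y(\pi_1)$.
\end{proof}

We now prove Theorem \ref{main} by induction on $\dim V$.
Write $D^0(\pi)$ for the representation it predicts.
If $\pi=\pi_c$, then $D^0(\pi_c)=\sigma_c$ by Theorem \ref{temp} (1) and the definition of $\kappa$.

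Suppose that the theorem holds for $\pi_1$.
Let $v_z$ be the number of segments with top $z$ in its symmetrized data.
If its chain is $\{A_0,\dots,c\}$ and its ladder has $r$ elements, put $b=c+r$ and $\CC^+=\{A_0,\dots,b\}$.
If there is no chain, put $\CC^+=\emptyset$, and read $\delta(y=-b-1)$ as $0$.
Compared with shortening everything, the rules add the exponents $\pm(A+1/2)$ to $D(\pi_1)$ for each $A\in\CC^+$,
with $0$ counted once.
So $u_z(\pi_1)=v_z-\delta(z\in\CC^+\text{ or }-z-1\in\CC^+)$, and Proposition \ref{order} gives
\begin{align}
n_y(\pi_1)&=v_{y-1}-v_y+\delta(y=-b-1)&&\text{for }y<0,\label{neg}\\
n_x(\pi_1)&=v_{x-1}-v_x-\delta(x-1\in\CC^+)+\delta(x\in\CC^+)+\delta(x=\hf)&&\text{for good }x>0.\label{pos}
\end{align}

\subsection{The case $\mm\neq0$}
Choose a segment $[x,y]_\rho$ of $\mm$ with minimal center, and take it from the ladder if possible.
Let $\pi_1$ be obtained by deleting it, and let $k$ be its multiplicity in the data of $\pi_1$.
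Put $Z=Z_\rho[x,y]$ and $\sigma_1=D(\pi_1)=D^0(\pi_1)$.
Then Lemma \ref{pole} (a) applies with $p=k$.
For $\pi_1$, we have $v_{y-1}=0$ and $v_y=k\,\delta(x=y)$, by the minimality of the center.

The centers decrease by at least $1$ along the ladder,
and the rules lower the center of a segment by at most $1/2$.
So in each case below, the segment given by Lemma \ref{two}
is not linked with any segment of $\sigma_1$ of smaller center.
By \eqref{add}, it is enough to decide whether $\pi$ is tight.

\vskip 5pt
\noindent\textit{Case 1: $[x,y]$ is in the ladder and $k=0$.}
It is the last element, and the other elements form the ladder of $\pi_1$.
So $y=-b-1$, and $n_y(\pi_1)=1$ by \eqref{neg}.
No segment of $\sigma_1$ has smaller center than $Z^-$, and none is equal to it. So $p'=0$.
By Proposition \ref{crit}, $\pi$ is not tight, as predicted.

In the remaining cases, $\pi$ and $\pi_1$ have the same ladder, and we must show that $\pi$ is tight.

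\vskip 5pt
\noindent\textit{Case 2: $y\neq-b-1$, or there is no chain.}
If $x=y$, then $n_y(\pi_1)=-k$ and $p'=0$, so $\pi$ is tight.
If $x>y$, then $n_y(\pi_1)=0$.
By Proposition \ref{crit}, the irreducible quotient $\pi'$ of $\rho|\cdot|^y\rtimes\pi_1$ has $h(\pi')=h(\pi_1)$.
By \eqref{mvw}, $\pi$ embeds in $Z_\rho[x,y+1]^*\times\rho^*|\cdot|^{-y}\rtimes\pi_1$,
and $\pi'$ is the socle of $\rho^*|\cdot|^{-y}\rtimes\pi_1$.
Hence $\pi'$ occurs in $\Jac_{d(x-y)}\pi$.
Proposition \ref{jac} gives $h(\pi)\leq h(\pi_1)+x-y$, so $\pi$ is tight.

\vskip 5pt
\noindent\textit{Case 3: $y=-b-1$, and we are not in Case 1.}
Since $[x,y]$ does not extend the ladder, we have $x\geq t_r$.
If $r>0$, the last element $[t_r,y+1]$ has strictly larger center, by our choice. So $x=t_r$.
If $r=0$, then $x\leq c$ because $x+y<0$. So the chain has an even end, and $x=c$.
In both cases, $x>y$ and $n_y(\pi_1)=1$.
The segment $[x-\hf,y+\hf]$ has minimal center in the data of $\sigma_1$.
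It occurs there $k+1$ times, the extra copy coming from the last element of the ladder or from the even end.
Hence $p'=k+1=p+n_y(\pi_1)$, and $\pi$ is tight.

\subsection{The case $\mm=0$}
Let $\pi=Z(\phi,\ep)$ be non-supercuspidal.
When $m(A)\geq2$, or $A$ is not good, we write $\pi_0$ for the representation with two copies of $A$ removed
(one each for $\rho$ and $\rho^*$ if they are different).
We put $\sigma_0=D(\pi_0)$.

\vskip 5pt
\noindent\textit{Step 1: some block $A$ is not good, or $m(A)\geq3$.}
Then $\pi=Z_A\rtimes\pi_0$, so that $D(\pi)=Z_{A-1/2}\rtimes\sigma_0$.
The chains of $\pi$ and $\pi_0$ agree.
The block $A-1/2$ is discarded, or is not good, or already occurs in $\sigma_0$.
Also, it is not linked with the segment coming from an even end.
Hence $D(\pi)=D^0(\pi)$ by Theorem \ref{temp} (2).

From now on, all blocks are good, with multiplicity at most $2$.
For a block $A$ with $m(A)=2$, let $\pi^\flat$ be obtained by changing the sign of $A$.
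Then $Z_A\rtimes\pi_0=\pi\oplus\pi^\flat$. By Corollary \ref{leib} and Theorem \ref{irr},
\begin{equation}\label{pair}
\parbox{0.85\textwidth}{$Z_{A-1/2}\rtimes\sigma_0$ is the direct sum of the irreducible representations $D(\pi')$,
for the tight $\pi'\in\{\pi,\pi^\flat\}$.}
\end{equation}
In Steps 2 and 3, we assume that there is no even end, so that $D^0(\pi)$ and $\sigma_0$ are co-tempered.

\vskip 5pt
\noindent\textit{Step 2: some block $x\geq1$ has $m(x-1)=0$ or $\ep(x)=\ep(x-1)$.}
Let $\pi_1$ be the highest $x$-derivative, obtained by lowering all copies of $x$. Put $y=x-1/2$.
We claim that $D^0(\pi_1)$ is the highest $y$-derivative of $D^0(\pi)$, of order
\[
j^0=m(x)-\delta\bigl(m(x-1)=0\text{ and }x-1\in\CC(\pi_1)\bigr).
\]
Suppose that $x-1\notin\CC(\pi_1)$. Then the chains of $\pi$ and $\pi_1$ agree.
In $D^0(\pi)$, the block $y$ has multiplicity $m(x)$, and $y-1$ is absent or has the same sign.
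So all copies of $y$ are lowered, as claimed.

Suppose that $x-1\in\CC(\pi_1)$. Then $m(x-1)\leq1$, since $\pi$ has no even end.
The chain of $\pi_1$ ends at $x-1$, with multiplicity $\mu=m(x)+m(x-1)$.
In $D^0(\pi)$, the block $y$ has multiplicity $\mu$, and $y-1$ is present with the opposite sign.
The second case of Theorem \ref{temp} (3) now gives the order $\mu-1=j^0$,
and it reproduces the rules (3) and (4) for $\pi_1$. This proves the claim.

By Lemma \ref{two}, $D(\pi)$ is a quotient of $(\rho|\cdot|^y)^j\rtimes D(\pi_1)$, where $j=h(\pi)-h(\pi_1)$.
So it remains to show that $j=j^0$, i.e., that $h(\pi)$ has the predicted value.
\begin{itemize}
\item
Let $m(x)=1$. By \eqref{pos}, $n_x(\pi_1)=m(x-1)+1-\delta(x-1\in\CC(\pi_1))$.
This vanishes exactly when $j^0=0$, and Proposition \ref{crit} gives $j=j^0$.
\item
Let $m(x)=2$. We must show that $\pi$ is tight in $Z_x\rtimes\pi_0$.
If $\sigma_0$ has no block $y$, this follows from \eqref{pair}.
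Otherwise, $x-1\in\CC(\pi_0)$, and $\pi_1=Z_{x-1}\rtimes\pi_0$.
Then $h(\pi)\leq h(\pi_1)+2=h(\pi_0)+2x$, so $\pi$ is tight again.
\end{itemize}

\vskip 5pt
\noindent\textit{Step 3: there is no such block.}
Then the blocks $A\geq0$ are consecutive, they start at $0$ or $1/2$, and their signs alternate.
Since $\pi$ is not supercuspidal, one of the following occurs.

(i) \textit{Some $A\geq1$ has $m(A)=2$.}
Since there is no even end, $A-1$ is not in the chain. So $Z_{A-1/2}\rtimes\sigma_0$ has two summands.
Step 2 applies to $\pi^\flat$, and identifies one summand with $D(\pi^\flat)$.
By \eqref{pair}, $D(\pi)$ is the other one, which is $D^0(\pi)$.

In the remaining cases, all blocks $A\geq1$ have multiplicity one.

(ii) \textit{We have $m(0)=2$.}
Then $\kappa\ep(0)=+$ and $D^0(\pi)=\sigma_0$.
By \eqref{pair}, it suffices to show that $\pi^\flat$ is not tight.
If $m(1)=0$, then $\alpha=0$, and this is the definition of $\kappa$.
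Otherwise, let $\pi_1$ be the highest $1$-derivative of $\pi^\flat$.
It has three blocks $0$, its chain is $\{0\}$, and $D^0(\pi_1)=\sigma_0$.
By \eqref{pos}, $n_1(\pi_1)=2$. So $h(\pi^\flat)=h(\pi_1)+1>h(\pi_0)$.

(iii) \textit{We have $m(1/2)=2$.}
Label $\pi$ and $\pi^\flat$ as $\pi^\pm$, according to the sign of the block $1/2$.
Let $\pi_1$ be obtained from $\pi^+$ by removing one copy of this block.
By Theorem \ref{temp} (3), $\pi^+$ is a quotient of $\rho|\cdot|^{1/2}\rtimes\pi_1$.
One of $\CC(\pi_0)$ and $\CC(\pi_1)$ is empty, and the other is $\{-1/2\}$.

If $\CC(\pi_0)=\{-1/2\}$, then $\pi^-$ has an even end, so that $\pi=\pi^+$.
Here $D(\pi_1)=\sigma_0$, so $h(\pi^+)\leq h(\pi_0)+1$.
Thus $\pi^+$ is tight, and $D(\pi^+)=\rho\rtimes\sigma_0=D^0(\pi^+)$.

If $\CC(\pi_0)=\emptyset$, then $\rho\rtimes\sigma_0$ has two summands, and both $\pi^\pm$ are tight.
Here $D(\pi_1)$ is the summand whose block $0$ has the sign $\kappa$.
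So $h(\pi^+)=h(\pi_1)$, and $D(\pi^+)=D(\pi_1)$ by Lemma \ref{two}.
The other summand is $D(\pi^-)$. Both are as predicted.

(iv) \textit{We have $m(1/2)=1$ and $\ep(1/2)=+$.}
Let $\pi_1$ be the highest $1/2$-derivative.
By \eqref{pos}, $n_{1/2}(\pi_1)=\delta(\CC(\pi_1)=\emptyset)$.
If $\CC(\pi_1)\neq\emptyset$, then $\pi$ is tight, and $D(\pi)=D(\pi_1)=D^0(\pi)$.
Otherwise, $D(\pi)$ is a summand of $\rho\rtimes D(\pi_1)$, and we must show that its block $0$ has the sign $\kappa$.

If $m(3/2)=1$, the block $1$ of $D(\pi)$ has the sign $-\kappa$.
The highest $3/2$-derivative of $\pi$ has order zero.
By Proposition \ref{jac}, the same holds for the highest $1$-derivative of $D(\pi)$.
So the blocks $0$ and $1$ have opposite signs, by Theorem \ref{temp} (3).

If $m(3/2)=0$, then $\pi_1=\pi_c$ and $\alpha'=0$.
By Proposition \ref{mackey}, $B_d(\rho|\cdot|^{1/2}\rtimes\pi_c)$ is an extension of $\rho|\cdot|^1\rtimes\sigma_c$ by $B_d(\pi_c)$.
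Comparing cuspidal supports, we see that $D(\pi)$ is a quotient of $B_d(\pi_c)$.
The sign is therefore $\kappa$, by definition.

\vskip 5pt
\noindent\textit{Step 4: the chain has an even end $c$.}
Take $A=c$. Then $\pi^\flat$ has no even end, and it is tight by Steps 2 and 3.
The representation $Z_{c-1/2}\rtimes\sigma_0$ is irreducible,
since either $c=0$, or $c-1\in\CC(\pi_0)$ and $\sigma_0$ has the block $c-1/2$.
By \eqref{pair}, $\pi$ is not tight.
By Lemma \ref{two}, $D(\pi)$ is a quotient of $Z_\rho[c-\hf,-c-\hf]\rtimes\sigma_0$,
and it is $D^0(\pi)$ by \eqref{add}.

This finishes the proof of Theorem \ref{main}. \qed

\end{document}
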